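# The Kodaira Dimension of Moduli of Abelian Surfaces with Canonical Level Structure

Claude

*Autonomous unpublished manuscript*

For a pair $D=(d_1,d_2)$ of positive integers with $d_1\mid d_2$, we write $\mathcal A_D^{lev}$ for the moduli space of complex abelian surfaces with a polarization of type $D$ and a canonical level structure. We write $\widetilde{\mathcal A}_D^{lev}$ for a smooth projective model of this threefold, and abbreviate the type $(1,d)$ to $d$.

Gross and Popescu [GP3] proved that $\mathcal A_d^{lev}$ is rational for $d=6,8,10$. Our aim is to determine the Kodaira dimension of $\widetilde{\mathcal A}_D^{lev}$ for every type $D$. The earlier results are as follows.

* $\mathcal A_d^{lev}$ is rational for $6\le d\le 10$ and $d=12$, and is birational to the Klein cubic for $d=11$ ([MS], [GP2], [GP3], [GP4]). The space $\mathcal A_{(2,4)}^{lev}$ is rational ([Ba]; see the introduction of [GP3]). So is $\mathcal A_{(3,3)}^{lev}$, which is birational to the Burkhardt quartic ([HS2], §IV.2).

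* Gritsenko [Gr] proved that the Kodaira dimension is non-negative for $d\ge13$, $d\ne14,15,16,18,20,24,30,36$, even without level structure.

* $\mathcal A_p^{lev}$ is of general type for primes $p\ge37$ ([HS1] and the appendix to [Gr]), and so is $\mathcal A_{p^2}^{lev}$ for primes $p\ge11$ ([OG], [GS]). Sankaran [Sa] proved general type for odd $d\ge17$ after passing to the bilevel cover. Zintl [Zi] computed the Chern numbers for prime $d$.

* $\mathcal A_{(n,n)}^{lev}$ is of general type for $n\ge4$ ([Ya]; see [HS2], §II.2). The moduli space of $(1,3)$-polarized surfaces with full level $2$ structure has a Calabi–Yau model ([BN], [GH]), and the one with full level $3$ structure is of general type [GH].

We will prove the following.

**Theorem 0.1.** *Let $\kappa$ be the Kodaira dimension of $\widetilde{\mathcal A}_D^{lev}$.*

a) *If $d_1d_2\le12$ and $D\ne(2,6)$, then $\mathcal A_D^{lev}$ is unirational, so $\kappa=-\infty$.*

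b) *If $D=(1,13)$ or $(2,6)$, then $\kappa=0$. In both cases $\mathcal A_D^{lev}$ is birational to a Calabi–Yau threefold with at worst terminal Gorenstein singularities.*

c) *If $D=(1,14)$, then $\kappa=2$, and $\mathcal A_D^{lev}$ is birational to a genus one fibration over $\mathbf P^2$.*

d) *If $d_1d_2\ge15$, then $\mathcal A_D^{lev}$ is of general type. For $D=(1,d)$, $d\ge15$, the canonical map is already generically finite.*

Part a) only collects known results, and the cases $d_1\ge4$ and $D=(3,9)$ of d) follow from the last item above. In particular, $\mathcal A_d^{lev}$ is of general type if and only if $d\ge15$.

Almost all our canonical forms come from one construction. A surface with canonical level structure is isogenous to a principally polarized surface with marked torsion points. Evaluating the six odd theta functions at six suitable marked points, and taking the determinant, gives a cusp form of weight $3$. Its first Fourier–Jacobi coefficient is usually a product of nine Jacobi theta functions, and this allows us to prove algebraic independence by hand. No study of the singularities of a compactification is needed.

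The upper bounds need separate arguments. For $d=13$ we count zeros of Jacobi forms at points of order $1$, $2$ and $3$. For $d=14$ we start from the projective model of [GP1] and find that it is fibred by curves of Poncelet type.

## 1 Preliminaries.

Write points of the Siegel space $\mathbf H_2$ as $\tau=\begin{pmatrix}\tau_1&\tau_2\\ \tau_2&\tau_3\end{pmatrix}$. The group $\mathrm{Sp}_4(\mathbf R)$ acts on $\mathbf H_2$ with the usual determinantal automorphy factor $J(g,\tau)$. It also acts from the right on row vectors $v=(x,y)\in\mathbf R^2\times\mathbf R^2$, preserving $\langle v,v'\rangle=x\cdot y'-y\cdot x'$. Put
$$M=\tfrac1{d_1}\mathbf Z\oplus\tfrac1{d_2}\mathbf Z,\qquad \Lambda=\mathbf Z^2\times(d_1\mathbf Z\oplus d_2\mathbf Z),\qquad \Lambda^\vee=M\times\mathbf Z^2 .$$
Then $\mathcal A_D^{lev}=\Gamma_D\backslash\mathbf H_2$ ([LB], Chapter 8), where
$$\Gamma_D=\{g\in \mathrm{Sp}_4(\mathbf Z)\mid \Lambda^\vee(g-1)\subseteq\Lambda\}.$$
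This is a normal subgroup of the paramodular group $\mathrm{Sp}(\Lambda)\subset\mathrm{Sp}_4(\mathbf Q)$. If $d_1'\mid d_1$ and $d_2'\mid d_2$, then $\Gamma_D\subseteq\Gamma_{D'}$, so $\mathcal A_D^{lev}$ is a finite cover of $\mathcal A_{D'}^{lev}$.

Let $R_k(D)$ be the space of modular forms $G$ of weight $3k$ for $\Gamma_D$ such that $G\,(d\tau_1\wedge d\tau_2\wedge d\tau_3)^k$ is holomorphic on $\widetilde{\mathcal A}_D^{lev}$. It is stable under $\mathrm{Sp}(\Lambda)$. By Freitag's extension theorem ([Fr], Kapitel III, §2), $R_1(D)$ is the space of cusp forms of weight $3$. We denote by $\mathcal K_D$ the field generated by the quotients of elements of $R_1(D)$. It too is stable under $\mathrm{Sp}(\Lambda)$, and $\kappa\ge\operatorname{trdeg}\mathcal K_D$.

Set $\tilde\tau=\operatorname{diag}(d_1,d_2)^{-1}\,\tau\,\operatorname{diag}(d_1,d_2)^{-1}$. The group $\Gamma_D$ contains all integral translations of $\tilde\tau$, so a modular form for $\Gamma_D$ has an expansion
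$$G=\sum_{n,r,m\in\mathbf Z}c(n,r,m)\,e^{2\pi i(n\tilde\tau_1+r\tilde\tau_2+m\tilde\tau_3)}.\tag{1.1}$$

**Lemma 1.1.** *If $G\in R_k(D)$ and $c(n,r,m)\ne0$, then $na^2+rab+mb^2\ge k$ for all coprime integers $a,b$.*

*Proof.* Choose $U\in \mathrm{SL}_2(\mathbf Z)$ with first column ${}^t(a,b)$. Write $\tilde\tau=U\rho\,{}^tU$ and $q=e^{2\pi i\rho_1}$. The term $(n,r,m)$ has order $na^2+rab+mb^2$ in $q$.

By Koecher's principle, all modular forms extend over $q=0$ as functions of $(q,\rho_2,\rho_3)$. Hence the map to $\widetilde{\mathcal A}_D^{lev}$ extends meromorphically, and holomorphic pluricanonical forms pull back to holomorphic ones. The pull-back of our form is a non-zero multiple of $G\,q^{-k}(dq\wedge d\rho_2\wedge d\rho_3)^k$. ∎

We next fix two tests for algebraic independence. Our series will be sums of terms $c\exp\pi i(\mu_1\tau_1+\mu_2\tau_2+\mu_3\tau_3)$, whose exponents have bounded denominators and satisfy $\mu_1,\mu_3\ge0$, $\mu_2^2\le4\mu_1\mu_3$. For such a series $F\ne0$:

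* the *order* of $F$ is the least $\mu_3$ which occurs;
* the *initial term* $\operatorname{in}F$ is the sum of the terms with this $\mu_3$;
* $\operatorname{val}F$ is the lexicographically least triple $(\mu_3,\mu_1,\mu_2)$ which occurs.

We extend these notions to quotients in the obvious way. Functions $f_i$ are algebraically independent if the $\operatorname{in}f_i$ are, since the part of lowest order of a relation is a relation among the initial terms. They are also algebraically independent if the vectors $\operatorname{val}f_i$ are linearly independent, since distinct monomials then have distinct values.

For $x\in\mathbf Q^2$ put $E(x)=\exp(\pi i\,x\tau\,{}^tx)$ and
$$T(x)=\sum_{n\in\mathbf Z}(-1)^nE(x_1+n+\tfrac12,\,x_2)=E(x)\,\vartheta(x_1\tau_1+x_2\tau_2).$$
Here $\vartheta(z)=\sum_n(-1)^ne^{\pi i(n+1/2)^2\tau_1+2\pi i(n+1/2)z}$ is the odd Jacobi theta function. The series $T(x)$ is odd in $x$, changes sign under $x_1\mapsto x_1+1$, and is identically zero only for $x\in\mathbf Z\times\{0\}$. When $D=(1,d)$ we write $T_a=T(0,a/d)$.

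**Lemma 1.2.** *Put $\nu(a)=(a^2,a^4,a^6)$, and let $a_i,b_i$ be positive integers. If the vectors $\nu(a_i)-\nu(b_i)$ are linearly independent, then the functions $T_{a_i}/T_{b_i}$ are algebraically independent.*

*Proof.* Let $z=\tau_2/d$. In terms of the Weierstrass $\sigma$-function, $\vartheta(z)=\vartheta'(0)e^{cz^2}\sigma(z)$ with $c=c(\tau_1)$. Moreover $\log(\sigma(z)/z)$ is a convergent power series in $s_2=-g_2z^4/240$ and $s_3=-g_3z^6/840$ with linear part $s_2+s_3$. Setting $s_1=\pi i\tau_3/d^2+cz^2$, we get
$$\log\frac{T_a}{T_b}=\log\frac ab+\big(\nu(a)-\nu(b)\big)\cdot(s_1,s_2,s_3)+(\text{terms of degree}\ge2\text{ in }s_2,s_3).$$
The Jacobian matrix of these logarithms with respect to $s$ has maximal rank at $s_2=s_3=0$, and so also nearby. Since $g_2^3/g_3^2$ is not constant, $s_1,s_2,s_3$ are local coordinates at a general point of $\mathbf H_2$ with $z$ small. ∎

By the Vandermonde determinant, the lemma applies to $T_{a_1}/T_b$, $T_{a_2}/T_b$, $T_{a_3}/T_b$ whenever $a_1,a_2,a_3,b$ are distinct.

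## 2 Determinants of odd theta functions.

Let $m=(a,b)\in\{0,\frac12\}^2\times\{0,\frac12\}^2$ run through the six odd characteristics, that is, those with $4a\cdot b$ odd. Each of the four coordinates equals $\frac12$ for exactly four of them. For $v=(x,y)\in\mathbf Q^4$ set
$$\theta_m(v)=e^{\pi i\,x\cdot(x\tau+y)}\,\theta[m](\tau,x\tau+y)=e^{\pi i\,x\cdot y}\sum_{n\in\mathbf Z^2+a}E(n+x)\,e^{2\pi i\,n\cdot(y+b)} .$$
Shifting the summation index gives, for $\lambda=(k,l)\in\mathbf Z^4$,
$$\theta_m(v+\lambda)=e^{\pi i\langle v,\lambda\rangle}\epsilon_m(\lambda)\,\theta_m(v),\qquad \epsilon_m(\lambda)=(-1)^{k\cdot l+2a\cdot l+2b\cdot k}.\tag{2.1}$$
The sign $\epsilon_m(\lambda)$ depends only on $\lambda$ modulo $2$, and $\prod_m\epsilon_m(\lambda)=1$. We define
$$\Phi(v_1,\dots,v_6;\tau)=\det\big(\theta_m(v_i)\big)_{i,m},$$
and identify $x\in\mathbf Q^2$ with $(x,0)$.

**Definition 2.1.** A coset $X$ of $2M$ in $M$ is *admissible* if all its elements generate the same subgroup of $(\mathbf Q/\mathbf Z_{(2)})^2$. Here $\mathbf Z_{(2)}$ is the ring of rational numbers with odd denominator.

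**Proposition 2.2.** *If $X$ is admissible and $x^1,\dots,x^6\in X$, then $\Phi(x^1,\dots,x^6)\in R_1(D)$.*

*Proof.* We first show that for $g\in \mathrm{Sp}_4(\mathbf Z)$,
$$\Phi(v_1,\dots,v_6;g\tau)=J(g,\tau)^3\,\Phi(v_1g,\dots,v_6g;\tau).\tag{2.2}$$
In our normalization, the theta transformation formula ([Ig], Chapter V, §1) reads
$$\theta_{g\cdot m}(v;g\tau)=c(g,m)\,J(g,\tau)^{1/2}\,\theta_m(vg;\tau).$$
Here $m\mapsto g\cdot m$ permutes the odd characteristics, and $c(g,m)$ is independent of $v$ and $\tau$. So (2.2) holds up to a constant $\chi(g)$. The six functions $\theta_m$ are linearly independent, so $\Phi$ is not identically zero and $\chi$ is a character.

To compute $\chi$ we change basis. The sixteen functions $n\mapsto 1_{\mathbf Z^2+a}(n)e^{2\pi in\cdot b}$ form a basis of the functions on $\frac12\mathbf Z^2/2\mathbf Z^2$, and each has the parity of its characteristic. Hence the six $\theta_m$ differ by a constant invertible matrix from the six series
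$$\phi_c(v)=e^{\pi i\,x\cdot y}\Big(\sum_{N\equiv c}-\sum_{N\equiv-c}\Big)E(\tfrac N2+x)\,e^{\pi iN\cdot y}.$$
The sums are over $N\in\mathbf Z^2$, the congruences are modulo $4$, and
$$c=(1,0),\ (0,1),\ (1,1),\ (2,1),\ (3,1),\ (1,2).$$
For the transvection $g:\tau_1\mapsto\tau_1+1$ we have $vg=(x,y+(x_1,0))$, and termwise $\phi_c(v;g\tau)=e^{\pi ic_1^2/4}\phi_c(vg;\tau)$. As $\sum c_1^2=16$, we get $\chi(g)=1$. The conjugates of $g$ generate $\mathrm{Sp}_4(\mathbf Z)$, so (2.2) follows.

Now let $g\in\Gamma_D$, $v_i=(x^i,0)$ and $\lambda_i=v_i(g-1)\in\Lambda$. Since $v_i-v_1\in2\Lambda^\vee$, we have $\lambda_i-\lambda_1\in2\Lambda$. Thus the integers $\langle v_i,\lambda_i\rangle$ all have the same parity, and $\epsilon_m(\lambda_i)=\epsilon_m(\lambda_1)$. By (2.1), replacing every $v_i$ by $v_ig$ multiplies the determinant by $(\pm1)^6\prod_m\epsilon_m(\lambda_1)=1$. So $\Phi(x^1,\dots,x^6)$ is a modular form of weight $3$ for $\Gamma_D$.

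To see that it is a cusp form, we must show by (2.2) that $\Phi(v_1h,\dots,v_6h)\to0$ as $\operatorname{Im}\tau_1\to\infty$, for every $h\in \mathrm{Sp}_4(\mathbf Z)$. The first coordinate of $v_ih$ is $\ell(x^i)$ for an integral linear form $\ell$. The entry $\theta_m(v_ih)$ stays bounded, and it tends to zero unless $\ell(x^i)+a_1\in\mathbf Z$. By admissibility, either all or none of the $\ell(x^i)$ lie in $\mathbf Z_{(2)}$. In the first case the columns with $a_1=\frac12$ tend to zero, and in the second case those with $a_1=0$ do. ∎

Let $e_2=(0,1)$.

**Proposition 2.3.** *There is a non-zero function $\gamma(\tau_1)$ with the following property. Suppose the second coordinates $t_i$ of $x^1,\dots,x^6\in\mathbf Q^2$ satisfy $0\le t_1<t_i<t_6\le1$ for $2\le i\le5$. Then*
$$\operatorname{in}\Phi(x^1,\dots,x^6)=\gamma\;T(x^1)\,T(e_2-x^6)\,T\Big(e_2-\frac12\sum_{i=2}^5x^i\Big)\prod_{2\le i<l\le5}T\Big(\frac{x^l-x^i}2\Big),$$
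*provided that the right-hand side is not zero.*

*Proof.* We use the columns $\phi_c(x)=\sum_{N\equiv c}\big(E(\frac N2+x)-E(\frac N2-x)\big)$. Let $t=x_2\in[0,1]$. Inspecting second coordinates, we find:

* $\phi_{(1,0)}(x)$ has order at least $t^2$. If $t<1$, its part of order $t^2$ is $T(x)$.

* $\phi_{(1,2)}(x)$ has order at least $(1-t)^2$. If $t>0$, its part of that order is $-T(e_2-x)$.

* $\phi_{(k,1)}(x)$ has order at least $(\frac12-t)^2$. If $0<t<1$, its part of that order is $-E(2w)\,\Theta_k(w_1\tau_1+w_2\tau_2)$, where
$$w=\tfrac14e_2-\tfrac12x,\qquad \Theta_k(z)=\sum_{n\equiv k\ (4)}e^{\pi in^2\tau_1/4+2\pi inz}.$$

Consider a term of the determinant which uses row $i$ in the column $(1,0)$ and row $l$ in the column $(1,2)$. Its order is at least
$$\sum_{j=1}^6(\tfrac12-t_j)^2+\tfrac12+t_i-t_l .$$
This bound is smallest exactly when $i=1$ and $l=6$. Up to a fixed non-zero constant, the part of $\Phi$ of that order is therefore
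$$T(x^1)\,T(e_2-x^6)\,\det\big(\Theta_k(z_i)\big)\prod_{i=2}^5E(2w^i),$$
where $w^i=\frac14e_2-\frac12x^i$ and $z_i=w^i_1\tau_1+w^i_2\tau_2$ for $2\le i\le5$.

The $\Theta_k$ form a basis of the theta functions with the same automorphy factor as $\vartheta^4$. The classical formula of Frobenius and Stickelberger [FS] then gives
$$\det\big(\Theta_k(z_i)\big)=\gamma_0(\tau_1)\,\vartheta\Big(\sum z_i\Big)\prod_{i<l}\vartheta(z_i-z_l),\qquad\gamma_0\ne0 .$$
Finally, $\prod E(2w^i)=E(\sum w^i)\prod_{i<l}E(w^i-w^l)$, because $\log E$ is a quadratic form. Multiplying these two identities gives the claim. ∎

For $D=(1,d)$ the coset $2\mathbf Z\times\{j/d\mid j\text{ odd}\}$ is admissible. For odd integers $0<j_1<\dots<j_6<d$, let $\Phi_{j_1,\dots,j_6}\in R_1(D)$ be the form attached to the points $(0,j_i/d)$. If $j_2+\dots+j_5\ne2d$, then
$$\operatorname{in}\Phi_{j_1,\dots,j_6}=\gamma\;T_{j_1}\,T_{d-j_6}\,T_{d-(j_2+\dots+j_5)/2}\prod_{2\le i<l\le5}T_{(j_l-j_i)/2}.\tag{2.3}$$
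Products of this kind are the theta blocks of [GSZ].

When $d_2$ is even, the determinants factor. Put
$$Y(x)=\sum_{n\in\mathbf Z}T(x+ne_2),\qquad P(x,x')=Y(x)\,Y(x'+\tfrac12e_2)-Y(x')\,Y(x+\tfrac12e_2).$$

**Lemma 2.4.** *Let $d_2$ be even and $X$ admissible, and suppose that $\Phi(x^1,\dots,x^6)\ne0$ for some $x^i\in X$. Then $\mathcal K_D$ contains all quotients of non-zero linear combinations of the $P(x,x')$ with $x,x'\in X$.*

*Proof.* We have $X+e_2=X$, and $\theta_m(x+e_2)=(-1)^{2b_2}\theta_m(x)$ by (2.1). So the span of the rows $(\theta_m(x))_m$, $x\in X$, contains their projections to the two columns with $b_2=0$, and also their projections to the other four columns. The entries in the first two columns are $iY(x)$ and $iY(x+\frac12e_2)$.

By Laplace expansion, some $4\times4$ minor $W$ of the other four columns is non-zero. By multilinearity, each product $P(x,x')\,W$ is a linear combination of the forms of Proposition 2.2. ∎

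For $D=(1,d)$ we write $Y_j=Y(0,j/d)=\sum_{a\equiv j\ (d)}T_a$. Then $Y_{-j}=-Y_j$, and $\operatorname{in}Y_j=T_j$ for $0<j<d/2$. The functions in Lemma 2.4 become
$$P_{j,k}=Y_jY_{k+d/2}-Y_kY_{j+d/2},\qquad j,k\text{ odd}.$$

## 3 Moduli of $(1,13)$-polarized abelian surfaces.

We begin with an estimate for Jacobi forms. The use of Taylor coefficients goes back to [EZ], §3. The idea of combining vanishing orders with the Fricke involution appears in [IPY].

**Lemma 3.1.** *Let $\varphi=\sum c(n,r)e^{2\pi i(n\tau_1+rz)}$ be a non-zero Jacobi form of weight $w$ and index $m$ for $\mathrm{SL}_2(\mathbf Z)$, and let $N$ be a positive integer. Suppose that $na^2+rab+mb^2\ge N$ whenever $c(n,r)\ne0$, $a\in\{1,2,3\}$ and $\gcd(a,b)=1$. Then*
$$m\ge31N-6w .$$
*If equality holds, then the coefficient of $z^{12N-w}$ in $\varphi$ is a non-zero constant multiple of $\eta(\tau_1)^{24N}$.*

*Proof.* For $(\alpha,\beta)\in\mathbf Q^2$ put
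$$\varphi_{\alpha,\beta}=e^{2\pi im(\alpha^2\tau_1+2\alpha z)}\varphi(\tau_1,z+\alpha\tau_1+\beta).$$
Up to roots of unity, these functions depend only on $(\alpha,\beta)$ modulo $\mathbf Z^2$, and $\mathrm{SL}_2(\mathbf Z)$ permutes them through its action on $(\mathbf Q/\mathbf Z)^2$ ([EZ], §1). So those with $(\alpha,\beta)$ of exact order $l$ all vanish to the same order $\mu_l$ along $z=0$.

Their leading Taylor coefficients are permuted in the same way, with weight $w+\mu_l$. A power of the product of these coefficients is therefore a non-zero modular form for $\mathrm{SL}_2(\mathbf Z)$. The exponents of $e^{2\pi i\tau_1}$ in $\varphi_{\alpha,\beta}$ are $n+r\alpha+m\alpha^2\ge N/a^2$, where $a$ is the denominator of $\alpha$.

For $l=1$ the valence formula gives $w+\mu_1\ge12N$. For $l=2,3$ there are $l-1$ points with $a=1$ and $l^2-l$ with $a=l$, so
$$\frac{(l^2-1)(w+\mu_l)}{12}\ge N\Big(l-1+\frac{l^2-l}{l^2}\Big)=\frac{(l^2-1)N}{l}.$$
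Thus $\mu_l\ge12N/l-w$ for $l=1,2,3$. For general $\tau_1$, the function $\varphi$ has $2m$ zeros in a period parallelogram. Hence
$$2m\ge\mu_1+3\mu_2+8\mu_3\ge62N-12w .$$
If equality holds, then $\mu_1=12N-w$. The leading coefficient at $z=0$ then has weight $12N$ and vanishes to order at least $N$ at the cusp, so it is a multiple of $\eta^{24N}$. ∎

**Theorem 3.2.** *For $D=(1,13)$ we have $\dim R_k(D)=1$ for all $k\ge1$.*

*Proof.* By (2.3), $\Phi_{1,3,5,7,9,11}$ has initial term $\gamma T_1^5T_2^3T_3\ne0$. So $R_k(D)\ne0$.

For a non-zero form $G$ as in (1.1), let $n(G)$ and $m(G)$ be the least values of $n$ and $m$ which occur. Both are additive on products. The group $\Gamma_D$ contains the copy of $\mathrm{SL}_2(\mathbf Z)$ acting on the $(x_1,y_1)$-plane, as well as the translation $\tilde\tau_2\mapsto\tilde\tau_2+1$. Hence the coefficient $\varphi_m$ of $e^{2\pi im\tilde\tau_3}$ in $G$ is a Jacobi form of index $m$ in the variables $\tau_1$ and $z=\tilde\tau_2$. If $0\ne G\in R_k(D)$, then Lemmas 1.1 and 3.1 give
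$$n(G)\ge k,\qquad m(G)\ge31k-18k=13k .\tag{3.1}$$

We claim that $m(G)=13k$. Suppose not. Let $G'$ be the product of the $h$ translates of $G$ under $\mathrm{Sp}(\Lambda)/\Gamma_D$, and put $K=hk$. Then $G'$ is a form of weight $3K$ for $\mathrm{Sp}(\Lambda)$. Applying (3.1) to each factor gives $n(G')\ge K$ and $m(G')>13K$.

The Fricke involution $V:(\tau_1,\tau_2,\tau_3)\mapsto(\tau_3/13,\tau_2,13\tau_1)$ carries $\Lambda$ to $\sqrt{13}\,\Lambda^\vee$, so it normalizes $\mathrm{Sp}(\Lambda)$. It sends the exponent $(n,r,m)$ to $(m/13,r,13n)$. Thus $H=G'\cdot(G'\circ V)$ is a form of weight $6K$ for $\mathrm{Sp}(\Lambda)$, with
$$N:=n(H)=n(G')+\tfrac1{13}m(G')>2K,\qquad m(H)=13N .$$

If $a\in\{1,2,3\}$ and $\gcd(a,b)=1$, there is a matrix $U=\begin{pmatrix}a&13c\\ b&e\end{pmatrix}\in \mathrm{SL}_2(\mathbf Z)$ with $c\in\mathbf Z$. The substitution $\tilde\tau\mapsto U\tilde\tau\,{}^tU$ belongs to $\mathrm{Sp}(\Lambda)$, so it leaves $H$ invariant. Hence $na^2+rab+mb^2\ge N$ for every exponent $(n,r,m)$ of $H$.

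We may therefore apply Lemma 3.1 to the first Fourier–Jacobi coefficient of $H$. It gives $13N\ge31N-36K$, that is, $N\le2K$. This contradiction proves the claim.

By the equality case of Lemma 3.1, the linear map sending $G\in R_k(D)$ to the coefficient of $z^{9k}$ in $\varphi_{13k}$ is injective, with values in $\mathbf C\,\eta^{24k}$. ∎

**Corollary 3.3.** *$\mathcal A_{13}^{lev}$ is birational to a projective threefold $Z$ with terminal Gorenstein singularities, $\omega_Z\cong\mathcal O_Z$ and $h^1(\mathcal O_Z)=h^2(\mathcal O_Z)=0$.*

*Proof.* By the minimal model and abundance theorems ([Mo], [Ka]), a threefold with $\kappa=0$ has a terminal projective model $Z$ with $K_Z$ torsion. Since $p_g=1$, the class $K_Z$ is effective, hence trivial. Smooth projective models of Siegel modular threefolds have irregularity zero (Freitag; see [GH], proof of Theorem 2.7). Terminal singularities are rational, so $h^1(\mathcal O_Z)=0$, and Serre duality gives $h^2(\mathcal O_Z)=0$. ∎

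**Remark 3.4.** It follows that $\Phi_{1,3,5,7,9,11}$ is a multiple of Gritsenko's paramodular cusp form of weight $3$ and level $13$ [Gr]. We have not decided whether $Z$ can be chosen non-singular.

## 4 Moduli of $(1,14)$-polarized abelian surfaces.

Let $A\subset\mathbf P^{13}$ be the surface attached to a general $\tau$, embedded by the theta functions $\theta[(0,j/14),0]$, $j\in\mathbf Z_{14}$. The two-torsion point $\frac12(\tau_1+1,\tau_2)$ has homogeneous coordinates $(Y_j)$. It lies in the subspace $\mathbf P_-=\{p\mid p_{-j}=-p_j\}$. Let $V_4$ be the group generated by $p_j\mapsto p_{j+7}$ and $p_j\mapsto(-1)^jp_j$. It preserves both $A$ and $\mathbf P_-$. We use two results of Gross and Popescu:

(I) The map $\mathcal A_{14}^{lev}\dashrightarrow\mathbf P_-/V_4$, which sends $A$ to the orbit $A\cap\mathbf P_-$, is birational onto its image ([GP1], §6; see also [GP4], §0).

(II) The matrix $(p_{i+j}p'_{i-j}+p_{i+j+7}p'_{i-j+7})_{0\le i,j\le6}$ has rank at most two for $p,p'\in A$ ([GP1], Corollary 2.7).

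Let $W$ be the space of odd functions on $\mathbf Z_7$, with coordinates $w_1,w_2,w_3$. Define $u,v\in W$ by $u_{j\bmod7}=Y_j$ for $j$ even, and $v_{j\bmod7}=Y_j$ for $j$ odd. Thus
$$u=(-Y_6,\,Y_2,\,-Y_4),\qquad v=(Y_1,\,-Y_5,\,Y_3).$$
Then $\mathbf P_-=\mathbf P(W\oplus W)$, and $V_4$ is generated by $(u,v)\mapsto(v,u)$ and $(u,v)\mapsto(u,-v)$.

Regard $\operatorname{Sym}^2W$ as the space of symmetric matrices $s=(s_{ij})$, and put
$$Q(s)=s_{11}s_{12}-s_{22}s_{23}-s_{33}s_{13}.$$
Note that $Q(w^2)$ is Klein's quartic. For a two-dimensional subspace $\ell\subset W$, let $C_\ell\subset\mathbf P(\operatorname{Sym}^2\ell)$ be the conic $Q=0$. It is smooth for general $\ell$, because for $\ell=\{w_3=w_1\}$ its equation is $s_{12}(s_{11}-s_{22})=s_{11}^2$.

The determinant is a second non-degenerate quadratic form on $\operatorname{Sym}^2\ell$. We write $\perp$ for orthogonality with respect to it, and set
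$$B_\ell=\{(s,s')\in C_\ell\times C_\ell\mid s\perp s'\}.$$
When $C_\ell$ is smooth, this is a curve of bidegree $(2,2)$ on $\mathbf P^1\times\mathbf P^1$.

**Theorem 4.1.** *For general $\ell\in\operatorname{Gr}(2,W)\cong\mathbf P^2$, the curve $B_\ell$ is smooth of genus one. The threefold $\mathcal A_{14}^{lev}$ is birational to the total space of this family of curves, and its Kodaira dimension is $2$.*

*Proof.* By (2.3), $\Phi_{1,3,5,7,9,11}\ne0$. Up to sign, the Plücker coordinates of $\langle u,v\rangle$ are the functions $P_{j,k}$, namely
$$Y_1Y_2-Y_5Y_6,\qquad Y_2Y_3-Y_4Y_5,\qquad Y_1Y_4-Y_3Y_6 .$$
Their quotients lie in $\mathcal K_D$ by Lemma 2.4. Dividing the second and third by the first gives the initial terms $T_3/T_1$ and $T_4/T_2$. These are algebraically independent by Lemma 1.2, since
$$\nu(3)-\nu(1)=8\,(1,10,91),\qquad\nu(4)-\nu(2)=12\,(1,20,336).\tag{4.1}$$
So $\kappa\ge2$, and the map $A\mapsto\langle u,v\rangle\in\operatorname{Gr}(2,W)$ is dominant.

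Apply (II) with $p=(u,\pm v)$ and $p'=(u,v)$. It shows that the two skew-symmetric matrices
$$(u_{i+j}u_{i-j}\pm v_{i+j}v_{i-j})_{0\le i,j\le3}$$
have rank at most two. Their Pfaffians are $-Q(u^2\pm v^2)$, so $Q(u^2\pm v^2)=0$. Clearly $u^2+v^2\perp u^2-v^2$. We obtain a map
$$\psi:A\longmapsto\big(\langle u,v\rangle,\ [u^2+v^2],\ [u^2-v^2]\big)$$
to the total space of the family $B_\ell$.

The only squares in the pencil spanned by $u^2+v^2$ and $u^2-v^2$ are $[u^2]$ and $[v^2]$. Any other pair with the same image is therefore $(\alpha u,\beta v)$ or $(\alpha v,\beta u)$, and necessarily $\alpha^2=\beta^2$. So it lies in the $V_4$-orbit of $[u:v]$. By (I), $\psi$ is birational onto its image.

The general fibre of this image over $\operatorname{Gr}(2,W)$ is a union of components of $B_\ell$. All components of a singular curve of bidegree $(2,2)$ are rational, whereas $\mathcal A_{14}^{lev}$ is not uniruled. So the general $B_\ell$ is smooth, hence irreducible of genus one, and the birational description follows.

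Finally, Iitaka's easy addition inequality bounds $\kappa$ by the dimension of the base plus the Kodaira dimension of the general fibre. This gives $\kappa\le2$. ∎

## 5 Moduli of $(1,d)$-polarized abelian surfaces, $d\ge15$.

**Theorem 5.1.** *If $D=(1,d)$ with $d\ge15$, then $\operatorname{trdeg}\mathcal K_D=3$.*

*Proof.* Let $\mathcal I$ be the multiplicative group of initial terms of non-zero elements of $\mathcal K_D$. It suffices to find three algebraically independent elements of $\mathcal I$. Put $\Pi=\gamma T_1^3T_2^2T_3$. By (2.3),
$$\operatorname{in}\Phi_{1,3,5,7,9,j}=\Pi\,T_1\,T_{d-12}\,T_{d-j}\qquad(j\text{ odd},\ 11\le j<d),\tag{5.1}$$
$$\operatorname{in}\Phi_{j,5,7,9,11,13}=\Pi\,T_j\,T_{d-16}\,T_{d-13}\qquad(j=1,3;\ d\ne16).\tag{5.2}$$

*The case $d\ge18$.* Take $j=11,13,15,17$ in (5.1). The quotients of the four functions $T_{d-j}$ lie in $\mathcal I$, and Lemma 1.2 applies.

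*The case $d=17$.* By (5.1), $\mathcal I$ contains $T_4/T_2$ and $T_6/T_2$. By (5.2), it contains $T_3/T_1$. The vector $\nu(6)-\nu(2)=32\,(1,40,1456)$ is linearly independent of the two vectors (4.1), so Lemma 1.2 applies.

*The case $d=15$.* Again $\mathcal I$ contains $T_4/T_2$ and $T_3/T_1$. By (2.3) it also contains
$$\operatorname{in}\big(\Phi_{1,3,5,7,11,13}/\Phi_{1,3,5,7,9,13}\big)=\frac{T_2T_4}{T_1T_3}.$$
Hence it contains the squares of $T_2/T_1$, $T_3/T_1$ and $T_4/T_1$. These are algebraically independent.

*The case $d=16$.* By (5.1), $\mathcal I$ contains $T_3/T_1$ and $T_5/T_1$. For a third element we use the action of $\mathrm{Sp}(\Lambda)$. We have
$$P_{j,1}+P_{j,7}=-(Y_1+Y_7)(Y_j+Y_{j+8}),$$
so $f=(Y_3+Y_{11})/(Y_1+Y_9)$ lies in $\mathcal K_D$ by Lemma 2.4.

The element $g\in\mathrm{Sp}(\Lambda)$ given by $(x_2,y_2)\mapsto(y_2/16,-16x_2)$ acts by
$$(\tau_1,\tau_2,\tau_3)\mapsto(\tau_1-\tau_2^2/\tau_3,\ 16\tau_2/\tau_3,\ -16^2/\tau_3).$$
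It turns $E(s,a/16)$ into $\exp\pi i\big(s^2\tau_1-(a-s\tau_2)^2/\tau_3\big)$. Poisson summation over $a\equiv j \pmod{16}$ gives
$$Y_j\circ g=\frac{\sqrt{-i\tau_3}}{16}\sum_{k\in\mathbf Z_{16}}e^{-2\pi ijk/16}\,Y_k .$$
So $(Y_j+Y_{j+8})\circ g$ equals $\sum_{k=2,4,6}\sin(\pi jk/8)\,Y_k$ times a factor independent of $j$. Therefore
$$f\circ g=\frac{Y_2+Y_6-\sqrt2\,Y_4}{Y_2+Y_6+\sqrt2\,Y_4}\in\mathcal K_D .$$
It follows that $Y_4/(Y_2+Y_6)\in\mathcal K_D$, and so $T_4/T_2\in\mathcal I$. The vector $\nu(5)-\nu(1)=24\,(1,26,651)$ is linearly independent of the two vectors (4.1), and Lemma 1.2 completes the proof. ∎

## 6 Moduli of abelian surfaces with a non-primitive polarization.

We write $\mathbf Z^4=U_1\oplus U_2$, where $U_i$ has coordinates $(x_i,y_i)$. In this section $\mathrm{SL}_2(\mathbf Z)$ and its principal congruence subgroup $\Gamma(2)$ act on $U_1$ and fix $U_2$.

**Proposition 6.1.** *For $D=(2,6)$ we have $\dim R_k(D)=1$ for all $k\ge1$.*

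*Proof.* In the variable $\tau'=\tau/2$, the group $\mathrm{Sp}(\Lambda)$ becomes the paramodular group of type $(1,3)$. The group $\Gamma_D$ contains $\Gamma(2)$. It lies in the subgroup of full level $2$, because $\frac12\Lambda\subset\Lambda^\vee$.

We use the Gritsenko–Nikulin cusp form $\Delta_1$ of weight one. It vanishes to order one on the paramodular translates of $\{\tau_2'=0\}$ and nowhere else. Its cube is a cusp form with trivial character for the subgroup of level $2$ ([GH], Proposition 1.1 and Lemma 2.1). Thus $\Delta_1^{3k}\in R_k(D)$.

Let $0\ne G\in R_k(D)$ vanish to order $\mu$ along $\tau_2'=0$. For general fixed $\tau_3'$, its leading Taylor coefficient is a non-zero modular form in $\tau_1'$, of weight $3k+\mu$ for $\Gamma(2)$. Apply Lemma 1.1 to the $\mathrm{SL}_2(\mathbf Z)$-translates of $G$, noting that $e^{2\pi i\tilde\tau_1}=e^{\pi i\tau_1'}$. It shows that this form vanishes to order at least $k$ at each of the three cusps of $\Gamma(2)$. The valence formula gives $(3k+\mu)/2\ge3k$, so $\mu\ge3k$.

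The same holds for all $\mathrm{Sp}(\Lambda)$-translates of $G$. Hence $G/\Delta_1^{3k}$ is a holomorphic modular form of weight zero, and so is constant. ∎

For the next type we supplement the determinants with products of even theta constants.

**Proposition 6.2.** *For $D=(2,8)$ we have $\operatorname{trdeg}\mathcal K_D=3$.*

*Proof.* We first construct one form $F$ from the admissible coset $X=\mathbf Z\times\{j/8\mid j\text{ odd}\}$. This coset is stable under translation by $\mathbf Z^2$. As in Lemma 2.4, the span of the rows therefore splits according to the three values of $b$, each of which belongs to two columns. So $R_1(D)$ contains the product $F$ of the three $2\times2$ minors formed from the rows $(0,\frac18)$ and $(0,\frac38)$.

For $0<t<\frac12$, the initial term of $\theta_m(0,t)$ is a non-zero constant times
$$E(0,t-a_2)\;\theta[a_1,b_1]\big(\tau_1,(t-a_2)\tau_2\big).$$
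If $b=(\frac12,0)$ or $(\frac12,\frac12)$, the two columns have different $a_2$. The two terms of the minor then have orders $\frac2{64}$ and $\frac{18}{64}$, and do not cancel. If $b=(0,\frac12)$, the minor is non-zero because $\theta[\frac12,0]/\theta[0,0]$ takes different values at $-3\tau_2/8$ and $-\tau_2/8$. So $F\ne0$. In the column $m$ all exponents $\mu_1$ are congruent to $a_1^2$ modulo $1$. Hence all exponents $\mu_1$ of $F$ are integers.

Now pass to the variables $\tau'=(\tau_1/2,\tau_2/4,\tau_3/8)$, $x'=(x_1,2x_2)$ and $y'=(y_1/2,y_2/4)$. The lattices $\Lambda$ and $\Lambda^\vee$ become $U_1\oplus2U_2$ and $\frac12U_1\oplus\frac14U_2$. Thus for $g\in\Gamma_D$,
$$U_1(g-1)\subseteq2U_1\oplus4U_2,\qquad U_2(g-1)\subseteq4U_1\oplus8U_2 .$$
The $U_1$-block of $g$ has determinant $\equiv1\pmod{16}$, so it is congruent modulo $8$ to some $h\in\Gamma(2)$. Then $gh^{-1}\equiv1\pmod4$, and its $U_1$- and $U_2$-blocks are $\equiv1\pmod8$. So $gh^{-1}$ lies in Igusa's group $\Gamma(4,8)$, and $\Gamma_D\subseteq\Gamma(4,8)\,\Gamma(2)$.

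Number the genus one characteristics $(\frac12,\frac12),(\frac12,0),(0,0),(0,\frac12)$ as $1,2,3,4$. Let $\theta_{\alpha\beta}(\tau')$ be the theta constant with characteristic $\alpha$ on $U_1$ and $\beta$ on $U_2$, and put
$$G_\beta=\theta_{11}^3\,\theta_{2\beta}\,\theta_{3\beta}\,\theta_{4\beta},\qquad\beta=2,3,4 .$$
A product of two theta constants is a form of weight one for $\Gamma(4,8)$ ([Ig], Chapter V). Under $\mathrm{SL}_2(\mathbf Z)$, the form $G_\beta$ transforms by a character. Its expansion in $\tau_1'$ starts with $e^{\pi i\tau_1'}$, so this character is $-1$ on $\tau_1'\mapsto\tau_1'+1$. It is therefore the sign character of $\mathrm{SL}_2(\mathbf Z)/\Gamma(2)$. Hence $G_\beta$ is a form of weight $3$ for $\Gamma_D$.

It is also a cusp form. Indeed, $\mathrm{Sp}_4(\mathbf Z)$ acts on the characteristics by affine transformations over $\mathbf F_2$ which preserve parity. The four characteristics in $G_\beta$ span an affine hyperplane which contains no other even characteristic, while the hyperplane $a_1=0$ contains six. So every translate of $G_\beta$ has a factor with $a_1=\frac12$, and that factor tends to zero as $\operatorname{Im}\tau_1'\to\infty$.

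Keeping only the lowest terms in $\tau_3'$, and among these the lowest in $\tau_1'$, we find
$$G_2/G_3=8e^{3\pi i\tau_3'/4}\cos(\pi\tau_2'/2)+\cdots,\qquad 1-G_4/G_3=4e^{\pi i\tau_3'}(2+\cos\pi\tau_2')+\cdots .$$
In the variables $\tau'$, these functions have $\operatorname{val}$ equal to $(\frac34,0,-\frac12)$ and $(1,0,-1)$. The second coordinate of $\operatorname{val}G_3$ is $1$, while that of $\operatorname{val}F$ is even. So $\operatorname{val}(F/G_3)$ is linearly independent of the previous two vectors. ∎

**Proposition 6.3.** *If $D=(2,d)$ with $d\ge10$, or $D=(3,6)$, then $\operatorname{trdeg}\mathcal K_D=3$.*

*Proof.* Let $D=(2,d)$. For $\xi\in\{0,\frac12\}$ the coset $(\xi+\mathbf Z)\times\{j/d\mid j\text{ odd}\}$ is admissible. For $a\in\{1,3\}$, let $F_{\xi,a}$ be the form attached to the points
$$(\xi,\tfrac1d),\quad(\xi,\tfrac3d),\quad(\xi+1,\tfrac3d),\quad(\xi,\tfrac5d),\quad(\xi+1,\tfrac5d),\quad(\xi,1-\tfrac ad).$$
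Proposition 2.3 gives $\operatorname{in}F_{\xi,a}=\pm C\,T(\xi,\frac1d)\,T(\xi,\frac ad)$, with $C\ne0$ independent of $\xi$ and $a$.

For $t>0$ we have $\operatorname{val}T(0,t)=(t^2,\frac14,-t)$ and $\operatorname{val}T(\frac12,t)=(t^2,0,0)$. So the quotients $F_{0,3}/F_{0,1}$, $F_{1/2,3}/F_{1/2,1}$ and $F_{0,1}/F_{1/2,1}$ have the linearly independent values
$$(\tfrac8{d^2},0,-\tfrac2d),\qquad(\tfrac8{d^2},0,0),\qquad(0,\tfrac12,-\tfrac2d).$$

Now let $D=(3,6)$. The coset $2M=\frac23\mathbf Z\times\frac13\mathbf Z$ is admissible. By Proposition 2.3, the form attached to
$$(\tfrac23,0),\quad(0,\tfrac13),\quad(\tfrac23,\tfrac13),\quad(\tfrac43,\tfrac13),\quad(0,\tfrac23),\quad(\tfrac23,1)$$
is non-zero, so Lemma 2.4 applies.

Take $x=(\frac23,0)$ and $x'=(\frac{2k}3,\frac13)$ with $k=0,\pm1$. Then $\operatorname{in}P(x,x')=T(\frac23,0)\,T(\frac{2k}3,-\frac16)$. The values of the second factor are $(\frac1{36},\frac14,-\frac16)$ and $(\frac1{36},\frac1{36},\mp\frac1{18})$, and their differences span $\{0\}\times\mathbf Q^2$.

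Next take $x=(\frac23,\frac13)$ and $x'=(-\frac23,\frac13)$. The two products in $P(x,x')$ have the distinct values $(\frac5{36},\frac1{18},\pm\frac16)$. So this $P$ has order $\frac5{36}$, while the previous three have order $\frac1{36}$. This supplies a third independent value. ∎

*Proof of Theorem 0.1.* a) Each of these spaces is covered by $\mathcal A_d^{lev}$ for some $7\le d\le12$, or by $\mathcal A_{(2,4)}^{lev}$, or by $\mathcal A_{(3,3)}^{lev}$. These are unirational by the results recalled in the introduction.

b) This follows from Theorem 3.2, Proposition 6.1 and Corollary 3.3, whose proof applies unchanged to $D=(2,6)$.

c) This is Theorem 4.1.

d) If $d_2\ge15$, then $\mathcal A_D^{lev}$ covers $\mathcal A_{d_2}^{lev}$, and Theorem 5.1 applies. That theorem also gives the statement about the canonical map. If $d_1\ge4$, then $\mathcal A_D^{lev}$ covers $\mathcal A_{(d_1,d_1)}^{lev}$, which is of general type by [Ya]. The types $(2,d)$ with $d\ge8$, and $(3,6)$, are settled by Propositions 6.2 and 6.3.

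Two types remain. The space $\mathcal A_{(3,12)}^{lev}$ covers $\mathcal A_{(3,6)}^{lev}$. The space $\mathcal A_{(3,9)}^{lev}$ covers the moduli space of $(1,3)$-polarized surfaces with full level $3$ structure, which is of general type by [GH], Theorem 3.1. ∎
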